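\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}
\setlist{leftmargin=*}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\gtwo}{\ensuremath{\mathrm{G}_2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\hkr}{\mathsf{r}}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\db}{\bar\partial}
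\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\rk}{rk}

\title{Metric conifold transitions between compact \gtwo-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realise conifold transitions between compact $7$-manifolds with holonomy \gtwo{} at the level of metrics, as proposed by Corti, Haskins, Nordstr\"om and Pacini. The main results are:
\begin{enumerate}
\item We construct compact spaces with holonomy \gtwo{} that have conifold singularities along circles. A real structure removes the infinite-dimensional obstruction to this construction.
\item We desingularise these spaces in two ways, by smoothing and by small resolution. Both give paths of holonomy \gtwo{} metrics that converge to the singular space and have finite length in the moduli space.
\item From an explicit nodal quartic $3$-fold we obtain a transition between simply connected \gtwo-manifolds with $b^3=155$ and $b^3=125$. A second example also changes $b^2$.
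\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

In this paper we construct compact simply connected $7$-manifolds $M_F$ and $M_Y$ with different Betti numbers, and on each a path of metrics with holonomy \gtwo, such that the two paths converge to the same compact singular space. The limit is singular along finitely many circles. Transverse to each circle it is modelled on the \emph{conifold}, the $3$-fold ordinary double point with its Ricci-flat K\"ahler cone metric. One can therefore travel from one \gtwo{} moduli space to the other by shrinking circles of $3$-spheres and then growing circles of $2$-spheres.

\subsubsection*{\gtwo-transitions}
Conifold transitions join the moduli spaces of topologically distinct Calabi--Yau $3$-folds. Their metric geometry was predicted in \cite{cdo,cgh} and established by Rong--Zhang \cite{rz}, Song \cite{song} and Hein--Sun \cite{hs}. The proofs rest on Yau's theorem and on pluripotential theory, neither of which has a \gtwo{} analogue. Partouche and Pioline \cite{pp} studied the induced transitions of quotients $(\Sph^1\times\mathrm{CY})/\Z_2$, but these do not have full holonomy. For full holonomy, the topology changes known so far come from resolving an orbifold in different ways \cite{joyce}.

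Corti, Haskins, Nordstr\"om and Pacini \cite[\S8]{chnp} suggested a source of genuine \gtwo{} conifold transitions. Let a nodal Fano $3$-fold have a smoothing $F$ and a projective small resolution $Y$. Kovalev's twisted connected sum construction \cite{kovalev}, applied to $F$ and $Y$ with a common second building block, gives $7$-manifolds $M_F$ and $M_Y$. They singled out as the ultimate aim the construction of \gtwo-metrics on $M_F$ and $M_Y$ with a common singular limit. The role of such transitions in M-theory is discussed by Halverson and Morrison \cite{hm}.

The closest earlier work is by Chen \cite{chen}. He constructed the asymptotically cylindrical (ACyl) Calabi--Yau $3$-folds with nodes that are needed, and we use his theorem. He also found that the obstruction space for their twisted connected sum is \emph{infinite-dimensional}. This left open even the existence of the singular space.

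\subsubsection*{An example}
Our general result is Theorem \ref{t:main}. It applies, for instance, to the quartic
\begin{equation}\label{e:quartic}
5\sum_{j=1}^4(x_j^2-x_0^2)^2=2\Bigl(\sum_{j=1}^4(x_j^2-x_0^2)\Bigr)^2
\end{equation}
in $\PP^4$, which has $16$ nodes. In Section \ref{s:examples} we find a second block for which the following holds.
\begin{itemize}
\item There is a compact space $\bar M$ with holonomy \gtwo{} and conifold singularities along $16$ circles.
\item The twisted connected sums $M_F$ and $M_Y$ are simply connected, with $b^2=0$, $b^3(M_F)=155$ and $b^3(M_Y)=125$.
\item Each carries a smooth path of holonomy \gtwo{} metrics that converges to $\bar M$ in the Gromov--Hausdorff sense and has finite length for the $L^2$ metric on the moduli space.
\end{itemize}
For degenerations to flat orbifolds, finiteness of the length is due to Langlais \cite{langlais}.

\subsubsection*{Removing the obstruction}
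We show that, modulo diffeomorphisms, the only unbounded term in a solution of the linearised gluing problem is governed by one function $a(\theta)$ on each singular circle. It measures the signed area of the $2$-sphere that would resolve the node over $\theta$; the two signs correspond to the two small resolutions. Now suppose that the node is real, with equation $y_1^2+y_2^2+y_3^2=y_4^2$. Then complex conjugation \emph{exchanges} the two small resolutions. We extend it to an involution $\sigma$ of the twisted connected sum that fixes the singular circles pointwise and sends the $3$-form $\varphi$ to $-\varphi$. Then $a=-a$, and the whole obstruction vanishes. Involutions of smooth twisted connected sums have been used before to find calibrated submanifolds; see \cite{kn}, \cite[\S7]{chnp} and \cite{bera}.

\subsubsection*{Desingularisation}
The small resolution breaks the symmetry, so we treat it only after the singular space has been built. We glue in asymptotically conical models and match their leading terms with a global harmonic form, as Chan \cite{chan} and Karigiannis \cite{kar} do for isolated singularities. As in the work of Joyce and Karigiannis \cite{jk}, the size of the exceptional sphere varies along the singular set and must not vanish. We prove that it is nearly constant when the neck is long.

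\subsubsection*{Structure of the paper}
Section \ref{s:prelim} describes the conifold and its homogeneous deformations. Section \ref{s:tcs} sets up the gluing and states the main theorem. Section \ref{s:analysis} proves the key regularity result near a singular circle. Sections \ref{s:singular} and \ref{s:trans} construct the singular spaces and the transitions. Section \ref{s:examples} gives examples, and Section \ref{s:close} discusses what remains open.

\section{Preliminaries: \gtwo-structures and the conifold}\label{s:prelim}

\subsection*{\gtwo-structures}
We follow \cite[Ch.~10]{joyce}. A \gtwo-structure $\varphi$ determines a metric, an orientation and a $4$-form $\Theta(\varphi)=*\varphi$, and $\Theta(-\varphi)=\Theta(\varphi)$. It is torsion-free if $d\varphi=d\Theta(\varphi)=0$. For small $\gamma$,
\[
\Theta(\varphi+\gamma)=\Theta(\varphi)+D\Theta_\varphi(\gamma)+Q_\varphi(\gamma),\qquad
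D\Theta_\varphi=*(\tfrac43\pi_1+\pi_7-\pi_{27}),
\]
where $Q_\varphi$ is a smooth pointwise function vanishing to second order. Hence
\begin{equation}\label{e:hv}
*\gamma+D\Theta_\varphi(\gamma)=h(\gamma)\,\Theta(\varphi)+v(\gamma)\wedge\varphi
\end{equation}
for a function $h(\gamma)$ and a $1$-form $v(\gamma)$, both pointwise linear in $\gamma$. An $\mathrm{SU}(3)$-structure $(\omega,\Omega)$ gives $\varphi=d\theta\wedge\omega+\Real\Omega$, with $\Theta(\varphi)=\frac12\omega^2-d\theta\wedge\Imag\Omega$.

\subsection*{The conifold}
Let $C=\{z\in\C^4\setminus0:\sum z_j^2=0\}$, with its Calabi--Yau cone structure $(\omega_C,\Omega_C)$ \cite{cdo}, and put $\varphi_C=d\theta\wedge\omega_C+\Real\Omega_C$. The radius $r$ is a multiple of $|z|^{2/3}$. The link $\Sigma\cong\Sph^2\times\Sph^3$ is a circle bundle over $\PP^1\times\PP^1$. Its contact form $\eta$ satisfies $d\eta=\varpi_1+\varpi_2$, where the $\varpi_j$ are round area forms on the two factors. We write
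\[
u=\tfrac12r^2,\qquad \omega_C=d(u\eta),\qquad \tau=\varpi_1-\varpi_2,\qquad E=r\partial_r .
\]
The harmonic forms $\tau$ and $\eta\wedge\tau$ span $H^2(\Sigma;\R)$ and $H^3(\Sigma;\R)$.

A $q$-form $\beta$ is \emph{homogeneous of order $\nu$} if $\Lie_E\beta=(\nu+q)\beta$, so that $|\beta|$ grows like $r^\nu$. We identify vector fields with $1$-forms. Estimates $O(r^\nu)$ always include the same bound for the derivatives $r^i\nabla^i\partial_\theta^j$. For tensors depending on $\theta$ only a fixed finite number of derivatives is meant; see Section \ref{s:analysis}.

The eigenvalues of the Laplacian on functions on $\Sigma$ are $6(j(j+1)+j'(j'+1))-3n^2$, where $j,j'\in\frac12\Z$ and $n$ is a common weight of the representations of spins $j$ and $j'$ \cite{gubser}. Thus the homogeneous harmonic functions on $C$ of order in $(-4,\sqrt{28}-2)$ are:
\begin{equation}\label{e:spec}
\begin{gathered}
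\text{real parts of holomorphic polynomials, of orders $0$, $\tfrac32$ and $3$;}\\
\text{Hamiltonians of the $\mathrm{SO}(4)$-action, of order $2$.}
\end{gathered}
\end{equation}

\subsection*{Resolutions and smoothings}
For $a\neq0$ define $U\geq|a|$ by $(U-|a|)^2(U+2|a|)=u^3$, and put
\[
\omega_a=d(U\eta)+a\tau,\qquad
\Upsilon_a=\tfrac12(U^2-a^2)\,\eta\wedge d\eta+a(U-|a|)\,\eta\wedge\tau .
\]
Then $(\omega_a,\Omega_C)$ is the Calabi--Yau structure of \cite{cdo} on the small resolution selected by the sign of $a$, and $d\Upsilon_a=\frac12\omega_a^2$. The form $\Upsilon_a$ is smooth across the exceptional curve, because $U-|a|$ is a smooth multiple of $|z|^2$. Since $U=u+O(a^2/u)$, for $r^2\gg|a|$ we have
\begin{equation}\label{e:res}
U\eta=u\eta+O(a^2r^{-3}),\qquad
\Upsilon_a=\tfrac12u^2\eta\wedge d\eta+au\,\eta\wedge\tau+O(a^2r^{-3}).
\end{equation}

The smoothing $\sum z_j^2=\epsilon$ carries the Calabi--Yau structure of \cite{cdo,stenzel}. As in \cite[\S5]{ch}, identify its end with that of $C$ by $z\mapsto z+\epsilon\bar z/2|z|^2$. Its explicit K\"ahler form then agrees with $\omega_C$ up to $O(r^{-6}\log r)$. The term linear in $\epsilon$ of its holomorphic volume form is closed, invariant under $\mathrm{SO}(4)\times\C^*$ and of type $(3,0)+(2,1)$. It is therefore a multiple of $(dr/r+i\eta)\wedge\tau$, and it is nonzero because the vanishing cycle has nonzero period. Taking $\epsilon$ to be a suitable multiple of $b\in\R\setminus0$, we get Calabi--Yau structures with
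\begin{equation}\label{e:smooth}
\omega^b=\omega_C+O(|b|^{5/3}r^{-5}),\qquad
\Omega^b=\Omega_C+b\,(\eta-i\,dr/r)\wedge\tau+O(b^2r^{-6}).
\end{equation}

\subsection*{Homogeneous forms}
Let $L^2_\nu$ have norm $\|r^{-\nu-3}\,\cdot\,\|_{L^2}$, so that $L^2=L^2_{-3}$. Let $\cD\subset\R$ be the discrete set of orders of homogeneous solutions of $(d+d^*)\beta=0$ on $C$. The next lemma is the standard result of separation of variables \cite{lm}. No logarithms occur, because the operator on the link is self-adjoint.

\begin{lemma}\label{l:expand}
Let $\nu'<\nu\notin\cD$. If $\beta\in L^2_{\nu'}$ and $(d+d^*)\beta\in L^2_{\nu-1}$ on $\{r<R\}$, then $\beta$ is a sum of homogeneous solutions with orders in $(\nu',\nu)$ and a remainder in $L^2_\nu$. All the terms depend linearly and boundedly on $(\beta,(d+d^*)\beta)$. If $\beta$ has pure degree or type then so do they, and the homogeneous terms are then closed and coclosed.
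\end{lemma}

We must identify these homogeneous terms. Related computations appear in \cite{hs} and \cite[\S5]{chen}; we give a direct proof of what we need.

\begin{lemma}\label{l:cone}\hfill
\begin{enumerate}
\item A closed and coclosed homogeneous $2$-form of order in $(-4,0)$ is a multiple of $\tau$.
\item A harmonic homogeneous $1$-form of order in $(-3,1)$ equals $d\Real l$ for a linear function $l$ on $\C^4$.
\item If $b_0,b_1$ are homogeneous forms of order $\nu\neq-2$ and $b_0+b_1\log r$ is harmonic, then $b_1=0$.
\item Let $\beta$ be a $\db$-closed $(p,1)$-form, $p\in\{0,2\}$, with $\Lie_E\beta=w\beta$ and $w>0$. Suppose that $\beta$ is a finite sum of eigenvectors of $\Lie_{JE}$. Then $\beta=\db(b_0+b_1\log r)$ with $\Lie_Eb_j=wb_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write the form as $r^{\nu+2}(\frac{dr}r\wedge a+b)$ with $a,b$ forms on $\Sigma$. The equations give $da=(\nu+2)b$, $d^*b=(\nu+4)a$ and $d^*a=db=0$. So $\Delta a=(\nu+2)(\nu+4)a$. As $\mathrm{Ric}_\Sigma=4g_\Sigma$, the eigenvalues on coclosed $1$-forms are at least $8$. Hence $a=0$, $b$ is harmonic, and $b=0$ unless $\nu=-2$.

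(ii) If $\beta$ is such a form then $d^*\beta=0$ by \eqref{e:spec}. Then $d\beta$ is coclosed and exact, so it vanishes by (i). Thus $\beta$ is the differential of a harmonic function, and we apply (iii) and \eqref{e:spec}.

(iii) In a radially parallel frame $\Delta=-\partial_r^2-\frac5r\partial_r+r^{-2}P$, with $P$ self-adjoint on $\Sigma$. The operator $P-\nu(\nu+4)$ kills $b_1$ and maps $b_0$ to $(2\nu+4)b_1$. So $b_1=0$.

(iv) Let $E'$ and $E''$ be the $(1,0)$ and $(0,1)$ parts of $E$. We may assume that $\Lie_{E''}\beta=c\beta$, that is, $\db(E''\ip\beta)=c\beta$. If $c\neq0$ we are done. If $c=0$ then $E''\ip\beta$ is holomorphic, and after subtracting $\db(\log r^2\,E''\ip\beta)$ we have $E''\ip\beta=0$. Then $\beta$ descends to a $\db$-closed $(0,1)$-form on $\PP^1\times\PP^1$ with values in $\mathcal E(n,n)$, where $n=2w/3$ is a positive integer. Here $\mathcal E=\oo$ if $p=0$, and $\mathcal E$ is an extension of $\Omega^1$ by $\Omega^2$ if $p=2$. So $\mathcal E(n,n)$ is filtered by line bundles $\oo(i,j)$ with $i,j\geq-1$, and its $H^1$ vanishes.
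\end{proof}

The finiteness hypothesis in (iv) holds for homogeneous harmonic forms, since those of a given order form a finite-dimensional space.

Let $\cG_\nu$ be the space of forms $\Lie_X\varphi_C+c\,d\theta\wedge\omega_C$, where $X$ is a $\theta$-invariant vector field on $\R\times C$ whose components along $\R$ and $C$ are homogeneous of order $\nu+1$, and $c=0$ unless $\nu=0$.

\begin{prop}\label{p:cone}
Let $\alpha$ and $\beta$ be a $2$-form and a $3$-form on $C$ that are closed, coclosed and homogeneous of order $\nu$. Put $\gamma=d\theta\wedge\alpha+\beta$.
\begin{enumerate}
\item If $-3<\nu<0$ and $\gamma\neq0$, then either $\nu=-2$ and $\gamma$ is a multiple of $d\theta\wedge\tau$, or $\nu=-\frac12$ and $\gamma=\Lie_{\nabla\Real l}\,\varphi_C$ with $l$ linear.
\item If $0\leq\nu<1$ then $\gamma\in\cG_\nu$.
\item If $0<\nu<\sqrt{28}-4$ and $\alpha$ has type $(1,1)$, then $\alpha=0$.
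\end{enumerate}
\end{prop}

\begin{proof}
We use freely that the $\mathrm{SU}(3)$-components of a harmonic form are harmonic.

\emph{Forms of type $(2,1)$.} Let $\beta'$ be a closed and coclosed $(2,1)$-form of order $\nu\in(-3,1)$. By \ref{l:cone}(iv), $\beta'=\db b$. The $(2,0)$-form $b$ is harmonic, so it is homogeneous by \ref{l:cone}(iii). Now $\partial b$ is holomorphic of order $\nu$, hence a constant multiple of $\Omega_C=\frac13d(E'\ip\Omega_C)$. We may therefore assume $\partial b=0$. Writing $b=X\ip\Omega_C$ gives
\begin{equation}\label{e:21}
\beta'=\Lie_X\Omega_C ,
\end{equation}
where $X$ is a real harmonic vector field of order $\nu+1$, and $X$ and $JX$ are divergence-free. In particular $\Lie_X\omega_C=d(JX)$ is closed and coclosed.

\emph{The form $\beta$.} Let $-3<\nu<1$. By \eqref{e:spec} and \ref{l:cone}(ii), $\beta=\Real(c\Omega_C+\omega_C\wedge dl+\beta_1)$ with $\beta_1$ primitive of type $(2,1)$. The first two terms are closed and coclosed. So is the third, since $*\beta_1=\pm i\beta_1$. By \eqref{e:21},
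\[
\beta=\Real(c\Omega_C)+\Lie_X\varphi_C-d\theta\wedge\Lie_X\omega_C .
\]
If $\nu<0$ then $c=0$. Moreover $X$ is the gradient of the real part of a linear function by \ref{l:cone}(ii), so $\Lie_X\omega_C=0$. With \ref{l:cone}(i) this proves (i). The vector fields $E$ and $JE$ show that $\Real(c\Omega_C)\in\cG_0$. So in proving (ii) we may assume $\beta=0$.

\emph{The form $\alpha$.} The trace of $\alpha$ is constant, and it vanishes unless $\nu=0$, so we may remove it. In case (ii) the $(2,0)+(0,2)$ part of $\alpha$ has the form $\nabla\Real l'\ip\Real\Omega_C$ by \ref{l:cone}(ii). To remove it, let $X_l$ be given by \eqref{e:21} for $\beta'=\omega_C\wedge dl$, chosen $\R$-linearly in $l$. Then
\[
d\theta\wedge\Lie_{X_l}\omega_C=\Lie_{X_l-(\Real l)\partial_\theta}\,\varphi_C\in\cG_{1/2}.
\]
Differentiating $\omega_C\wedge\Omega_C=0$ gives $\Lie_{X_l}\omega_C\wedge\Omega_C=-\omega_C^2\wedge dl$. So the map sending $l$ to the function $l'$ associated with $\Lie_{X_l}\omega_C$ is injective, hence bijective.

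Thus in both (ii) and (iii) we may assume that $\alpha$ is a primitive $(1,1)$-form. We have $(\nu+2)\alpha=d(E\ip\alpha)$. Applying \ref{l:cone}(iv) to $E'\ip\alpha$ gives $\alpha=i\partial\db f$ with $f$ real and harmonic, and $f$ is homogeneous of order $\nu+2$ by \ref{l:cone}(iii). By \eqref{e:spec}, either $\alpha=0$, or $\nu=0$ and $f$ is a Hamiltonian. In the latter case $\nabla f\in\mathfrak{so}(4,\C)$ preserves $\Omega_C$, so $2\,d\theta\wedge\alpha=\Lie_{\nabla f}\varphi_C$.
\end{proof}

\section{Twisted connected sums of nodal building blocks}\label{s:tcs}

\subsection*{Building blocks with involution}
A \emph{building block} \cite[\S3]{chnp} is a smooth projective $3$-fold $Z$ with a morphism $f\colon Z\to\PP^1$ whose fibre $S=f^{-1}(\infty)$ is a smooth anticanonical K3 surface. One also requires that $-K_Z$ and the image $N$ of $H^2(Z;\Z)\to H^2(S;\Z)$ be primitive, and that $H^3(Z;\Z)$ be torsion-free. Then $V=Z\setminus S$ is simply connected, and the image of $H^3(V)\to H^3(\Sph^1\times S)\cong H^2(S)$ is $N^\perp$ \cite[\S4]{chnp}.

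\begin{definition}
A \emph{nodal block} is a projective $3$-fold $Z_+$ with $e$ nodes, a very ample class $A$, and a morphism $f_+\colon Z_+\to\PP^1$ whose fibre $S_+=f_+^{-1}(\infty)$ is a smooth anticanonical K3 surface. We require $(Z_+,A,f_+)$ to be the central fibre of a projective family over a disc, with smooth total space, whose other fibres $Z_F$ are building blocks.

A \emph{Lorentzian real structure} on $Z_+$ is an antiholomorphic involution $\sigma_+$, with $f_+\circ\sigma_+=\bar f_+$ and $\sigma_+^*A=-A$, that fixes every node and exchanges the two rulings of its tangent cone.
\end{definition}

The last condition says that the real quadratic form defining the node has signature $(3,1)$, up to sign.

\begin{definition}
Let $Z_+$ be a nodal block with a Lorentzian real structure. Let $Z_-$ be a building block with a holomorphic involution $\sigma_-$ such that $f_-\circ\sigma_-=f_-$. An \emph{equivariant matching} consists of hyper-K\"ahler structures $(\omega^I_\pm,\omega^J_\pm,\omega^K_\pm)$ on $S_\pm$, with $I_\pm$ the given complex structures, and a diffeomorphism $\hkr\colon S_+\to S_-$, such that
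\begin{itemize}
\item $[\omega^I_+]$ is a multiple of $A|_{S_+}$, and $[\omega^I_-]$ is the restriction of a K\"ahler class on $Z_-$;
\item $\hkr^*(\omega^I_-,\omega^J_-,\omega^K_-)=(\omega^J_+,\omega^I_+,-\omega^K_+)$ and $\hkr\circ\sigma_+=\sigma_-\circ\hkr$.
\end{itemize}
\end{definition}

By uniqueness of Ricci-flat K\"ahler metrics $\sigma_+^*\omega^I_+=-\omega^I_+$, so both involutions act isometrically on the K3 surface. As $\sigma_-$ is holomorphic, $\sigma_+$ preserves $\omega^J_+$ and reverses $\omega^K_+$.

\subsection*{ACyl Calabi--Yau structures}
Let $V_\pm$ be the smooth locus of $Z_\pm\setminus S_\pm$. Trivialise $f_\pm$ equivariantly near $S_\pm$ and write $f_\pm=e^{t+i\vartheta}$. We use the following existence result. For $V_-$ it is due to Haskins, Hein and Nordstr\"om \cite[Theorem D]{hhn}; see also \cite[\S3]{chnp}. For $V_+$ it is due to Chen \cite[Theorem 1.1]{chen}, in the form used in \cite[Proposition 1.2]{chen}.

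\begin{theorem}\label{t:acyl}
After a common rescaling of the hyper-K\"ahler structures, there are Calabi--Yau structures $(\omega_\pm,\Omega_\pm)$ on $V_\pm$ that converge exponentially with all derivatives, as $t\to\infty$, to
\[
\bigl(dt\wedge d\vartheta+\omega^I_\pm,\ (d\vartheta-i\,dt)\wedge(\omega^J_\pm+i\omega^K_\pm)\bigr).
\]
The form $\Omega_\pm$ has a simple pole along $S_\pm$. The class $[\omega_+]$ is a multiple of $A$, and $[\omega_-]$ is the restriction of any prescribed K\"ahler class extending $[\omega^I_-]$. Each node has a holomorphic chart in which $\omega_+=\omega_C+O(r^\lambda)$ for some $\lambda>0$.
\end{theorem}

By averaging we take $[\omega_-]$ to be $\sigma_-$-invariant.

\begin{lemma}\label{l:sym}
We have $\sigma_+^*(\omega_+,\Omega_+)=(-\omega_+,-\bar\Omega_+)$ and $\sigma_-^*(\omega_-,\Omega_-)=(\omega_-,-\Omega_-)$. The chart at each node can be chosen so that $(\omega_+,\Omega_+)=(\omega_C,\Omega_C)+O(r^{5/4})$, and then
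\begin{equation}\label{e:parity}
\sigma_+^*\tau=\tau+O(r^{-1/2}),\qquad \sigma_+^*(\eta\wedge\tau)=-\eta\wedge\tau+O(r^{-3/2}).
\end{equation}
\end{lemma}

\begin{proof}
The forms $\Omega_\pm$ are determined by their limits, which gives their symmetry. Put $\omega=\omega_\pm$ and $\omega'=\mp\sigma_\pm^*\omega$. These are cohomologous K\"ahler forms with the same volume form and the same limit, and they are uniformly equivalent near the nodes. Their difference decays exponentially and has a bounded primitive, so $\int(\omega'-\omega)^2\wedge(\omega'+\omega)=0$. If $\lambda_1,\lambda_2,\lambda_3$ are the eigenvalues of $\omega'$ relative to $\omega$, then $\lambda_1\lambda_2\lambda_3=1$ and the integrand is a positive multiple of $\sum(2-\lambda_j-\lambda_j^{-1})$. Hence $\omega'=\omega$.

Near a node $\Omega_+/\Omega_C$ is holomorphic, with modulus $1$ at the vertex. After rotating the chart it equals $1+O(r^{3/2})$. By the Monge--Amp\`ere equation, the closed $(1,1)$-form $\alpha=\omega_+-\omega_C$ has trace $O(r^{\lambda'})$ with $\lambda'=\min(2\lambda,\frac32)$. So $d^*\alpha=O(r^{\lambda'-1})$. By Lemma \ref{l:expand}, Proposition \ref{p:cone}(iii) and elliptic estimates, we may replace $\lambda$ by any number below $\min(\lambda',\sqrt{28}-4)$. Since $\sqrt{28}-4>\frac54$, finitely many steps give $\lambda=\frac54$.

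The linear part of $\sigma_+$ at the node is an antiholomorphic isometry of $C$ exchanging the rulings. It sends $(\eta,\varpi_1,\varpi_2)$ to $-(\eta,\varpi_2,\varpi_1)$, and it differs from $\sigma_+$ by a relative error $O(|z|)=O(r^{3/2})$. This gives \eqref{e:parity}.
\end{proof}

\subsection*{The gluing}
On $\Sph^1\times V_\pm$, the product $3$-form and its dual $4$-form differ from their limits by exact forms, with primitives obtained by integrating from $t=\infty$. Cut off these primitives on $T-1\leq t\leq T$, and glue the two regions $t<T+1$ by
\begin{equation}\label{e:glue}
(\theta,t,\vartheta,y)\mapsto(\vartheta,\,2T+1-t,\,\theta,\,\hkr(y)).
\end{equation}
As in \cite[\S3]{chnp} we get a $7$-manifold $M$, a closed \gtwo-structure $\varphi_T$ and a closed $4$-form $\psi_T$. The error $\varsigma_T=\Theta(\varphi_T)-\psi_T$ is supported in the neck and is $O(e^{-cT})$ with all derivatives, for some $c>0$. The manifold $M$ has one incomplete end for each node, which is completed by adding a circle.

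The maps $(\theta,y)\mapsto(\theta,\sigma_+y)$ on $\Sph^1\times V_+$ and $(\theta,y)\mapsto(-\theta,\sigma_-y)$ on $\Sph^1\times V_-$ agree under \eqref{e:glue}. They define an involution $\sigma$ of $M$ with
\[
\sigma^*\varphi_T=-\varphi_T,\qquad\sigma^*\psi_T=\psi_T .
\]
Call a form \emph{odd} if $\sigma^*$ changes its sign. Since $\sigma$ is an orientation-reversing isometry, $*$ takes invariant $4$-forms to odd $3$-forms.

Let $Z_Y\to Z_+$ be a small resolution, with exceptional curves $\Gamma_1,\dots,\Gamma_e$. Replacing $Z_+$ by $Z_F$ or $Z_Y$ in the gluing \eqref{e:glue} gives closed $7$-manifolds $M_F$ and $M_Y$. The complement of $M$ has codimension $3$ in $M_F$ and codimension $4$ in $M_Y$. By van Kampen's theorem $M_F$ is simply connected, hence so are $M$ and $M_Y$. Consider the conditions:
\begin{enumerate}
\item[(F)] $\sum b_i[\Gamma_i]=0$ in $H_2(Z_Y;\R)$ for some real numbers $b_i$, all nonzero;
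\item[(Y)] there is $\kappa\in H^2(Z_Y;\R)$ with $\kappa\cdot\Gamma_i>0$ for all $i$ and $\kappa|_{S_+}\perp\hkr^*N_-$.
\end{enumerate}

\begin{theorem}\label{t:main}
Given an equivariant matching, the following hold for every sufficiently large $T$.
\begin{enumerate}
\item $M$ carries a torsion-free \gtwo-structure $\bphi$ with holonomy \gtwo{} such that, on the $i$th end,
\[
\bphi=L_i\,d\theta\wedge\omega_C+\Real\Omega_C+O(r^{2/3})
\]
for a constant $L_i>0$. Its metric completion $\bar M$ is compact, and $\bar M\setminus M$ consists of $e$ circles.
\item If \textup{(F)} holds, then $M_F$ carries a smooth path $\tilde\varphi_s$, $0<s\leq s_0$, of torsion-free \gtwo-structures with holonomy \gtwo. As $s\to0$ they converge to $\bphi$ uniformly on compact subsets of $M$, and to $\bar M$ in the Gromov--Hausdorff sense. The path has finite length for the $L^2$ metric on the moduli space.
\item If \textup{(Y)} holds, then the same is true of $M_Y$, with the same limit $(\bar M,\bphi)$.
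\end{enumerate}
\end{theorem}

\section{Analysis near a circle of nodes}\label{s:analysis}

Let $\cN_R=\Sph^1\times\{r<R\}\subset\Sph^1\times C$. Fix $m=20$, and let $W_\nu$ be the space of tensors with finite norm
\[
\|\gamma\|_\nu^2=\sum_{j\leq m,\ i+j\leq m+1}\|r^i\nabla^i\partial_\theta^j\gamma\|_{L^2_\nu}^2 ,
\]
where $\nabla$ is the $7$-dimensional covariant derivative. Equivalently, $r^{-\nu}\gamma$ and $r^{1-\nu}\nabla\gamma$ are of Sobolev class $H^m$ on the cylinder with coordinate $\log r$ and cross-section $\Sph^1\times\Sigma$. It follows that $W_\nu\cdot W_{\nu'}\subset W_{\nu+\nu'}$, and that smooth pointwise functions vanishing at $0$ act smoothly on small elements of $W_\nu$ when $\nu\geq0$. Also, elements of $W_\nu$ are $O(r^\nu)$ with $16$ derivatives, which is more than we will use.

We study pairs of $3$-forms satisfying
\begin{equation}\label{e:lin}
d\gamma=0,\qquad d^*\gamma=d^*\xi
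\end{equation}
away from $r=0$. A form has \emph{frequency $k$} if $\partial_\theta\gamma=ik\gamma$.

\begin{lemma}\label{l:energy}
Let $\mathcal U$ be an open subset of $C$ or $V_+$, and give $\Sph^1\times\mathcal U$ the product metric. Let $\gamma$ and $\xi$ solve \eqref{e:lin}, have frequency $k\neq0$, and lie in $L^2_\nu$ near the nodes for some $\nu>-\frac52$. Let $w\geq0$ be a Lipschitz function on $\mathcal U$ whose support is compact once the nodes are added. Then, in $L^2$ norms,
\[
\|w\gamma\|\leq2\|w\xi\|+\tfrac2{|k|}\bigl\||dw|\,\gamma\bigr\| .
\]
\end{lemma}

\begin{proof}
By Cartan's formula $\gamma=d\beta$ with $\beta=(\partial_\theta\ip\gamma)/ik$. We have $\langle\gamma-\xi,d(w^2\beta)\rangle_{L^2}=0$, because cutting off at $r=\rho$ produces an error $O(\rho^{2\nu+5})$. Expanding this identity gives $\|w(\gamma-\xi)\|\leq\|w\xi\|+2\||dw|\beta\|$.
\end{proof}

The next result is the heart of the analysis. The idea of absorbing the low-order terms by diffeomorphisms is familiar from isolated singularities \cite{hs}. Here there are infinitely many such terms. We avoid any loss of derivatives by cutting off the one of frequency $k$ at radius $1/|k|$.

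\begin{prop}\label{p:local}
Let $\nu\in(-\frac52,\frac34)\setminus\cD$, and let $\gamma\in L^2(\cN_2)$ and $\xi\in W_\nu(\cN_2)$ solve \eqref{e:lin}. The following hold on $\cN_1$. All the terms depend linearly on $\gamma$, and their norms are $\lesssim\|\gamma\|_{L^2}+\|\xi\|_\nu$.
\begin{enumerate}
\item If $\nu<-2$ then $\gamma\in W_\nu$.
\item If $-2<\nu<-1$ then $\gamma=a(\theta)\,d\theta\wedge\tau+\gamma'$, with $a\in H^m(\Sph^1)$ and $\gamma'\in W_\nu$.
\item If $-2<\nu<-\frac12$ and the function $a$ of \textup{(ii)} vanishes, then $\gamma\in W_\nu$.
\item If $\nu>\frac12$ and $a=0$, then
\[
\gamma=\Lie_X\varphi_C+c\,d\theta\wedge\omega_C+\gamma',
\]
where $c\in\R$, $\gamma'\in W_\nu$, and $X$ is a smooth vector field vanishing near $r=1$. Moreover $\Lie_X\epsilon\in W_\nu$ for any fixed $\theta$-invariant $3$-form $\epsilon=O(r^{5/4})$.
\end{enumerate}
The radii $1<2$ may be replaced by any others.
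\end{prop}

\begin{proof}
Let $\gamma_k$ and $\xi_k$ be the components of frequency $k$. Put $[\xi_k]=\|\xi_k\|_{L^2_\nu}+\|r\nabla\xi_k\|_{L^2_\nu}$. Let $\chi(r)$ equal $1$ for $r\leq\frac12$ and $0$ for $r\geq\frac34$.

\emph{Step 1: a fixed frequency.} Write $\gamma_k=e^{ik\theta}(d\theta\wedge\alpha+\beta)$. By \eqref{e:lin}, the forms $(d+d^*)\alpha$ and $(d+d^*)\beta$ on $C$ are bounded by a multiple of $|\gamma_k|+|\xi_k|+|\nabla\xi_k|$. Starting from $L^2_{-3}$, we can therefore apply Lemma \ref{l:expand} repeatedly, raising the weight by at most $1$ each time, until we meet a homogeneous term. By Proposition \ref{p:cone}(i), the only possible term of order below $-\frac12$ is $a_ke^{ik\theta}d\theta\wedge\tau$. This deals with cases (i)--(iii).

In case (iv) the first term is $e^{ik\theta}\Lie_{\nabla l}\,\varphi_C$, where $l$ is a linear combination of the $z_j$ and $\bar z_j$. Solving a Bessel equation gives a harmonic function $H=e^{ik\theta}(1+O(r^2))\,l$ on $\Sph^1\times C$. The $2$-form $\nabla H\ip\varphi_C=*(dH\wedge\Theta(\varphi_C))$ is harmonic and coclosed, so $\Lie_{\nabla H}\varphi_C$ is closed and coclosed. Subtracting it leaves a solution of \eqref{e:lin} that lies in $L^2_{\nu'}$ for all $\nu'<0$. One more application of Lemma \ref{l:expand} reaches the weight $\nu$. By Proposition \ref{p:cone}(ii), the terms that appear have the form $e^{ik\theta}(\Lie_{X_0}\varphi_C+c\,d\theta\wedge\omega_C)$ with $X_0=O(r)$. For $k\neq0$ such a term equals $\Lie_X\varphi_C+O(r)$, where $X=e^{ik\theta}(X_0+\frac c{ik}\partial_\theta)$.

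In every case we get $\gamma_k=\gamma_k''+\gamma_k'$ with $\gamma''_k$ in a fixed finite-dimensional space. This space is zero in (i) and (iii). In (ii) it is spanned by $\chi e^{ik\theta}d\theta\wedge\tau$. In (iv) it is spanned by the forms $\Lie_{\chi X}\varphi_C$ for the vector fields above, together with $\chi\,d\theta\wedge\omega_C$ if $k=0$. The coefficients of $\gamma_k''$ and the norm $\|\gamma_k'\|_{L^2_\nu(\cN_1)}$ are $\lesssim\|\gamma_k\|_{L^2(\cN_1)}+[\xi_k]$.

Note that $(d+d^*)\gamma_k''\in W_{\nu-1}$, since it is $O(r^{-2})$ in (ii) and $O(1)$ in (iv). Also, each $\chi X$ has the form $X'+f\partial_\theta$ with $X'=O(r^{1/2})$ and $df=O(1)$. Hence
\[
\Lie_{\chi X}\epsilon=\Lie_{X'}\epsilon+df\wedge(\partial_\theta\ip\epsilon)=O(r^{3/4}),
\]
which lies in $W_\nu$.

\emph{Step 2: uniformity in $k$.} Let $k\neq0$. By Step 1, Lemma \ref{l:energy} applies to $\gamma_k$. Take $w=\zeta(r)(r+R/|k|)^{-\nu-3}$, where $\zeta$ decreases from $1$ to $0$ across $\cN'=\{\frac32\leq r\leq\frac74\}$. For a large $R$ independent of $k$, the derivative of the second factor can be absorbed on the left-hand side. We obtain
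\begin{equation}\label{e:agmon}
|k|^{\nu+3}\|\gamma_k\|_{L^2(r<1/|k|)}+\|\gamma_k\|_{L^2_\nu(1/|k|<r<3/2)}\lesssim[\xi_k]+\|\gamma_k\|_{L^2(\cN')} .
\end{equation}
Dilating $\R\times C$ by $|k|$ turns $\gamma_k$ on $\{r<1/|k|\}$ into a solution of frequency $\pm1$ on $\{r<1\}$. Decompose that solution by Step 1 and scale back. The first term of \eqref{e:agmon} is exactly the rescaled $L^2$ norm required in Step 1. We get $\gamma_k=\gamma_k''+\gamma_k'$, with $\gamma_k''$ supported in $r<1/|k|$, and
\begin{equation}\label{e:unif}
\|\gamma_k'\|_{L^2_\nu(\cN_{3/2})}+\sum_{i\leq m}\|r^i\nabla^i(d+d^*)\gamma_k''\|_{L^2_{\nu-1}}\lesssim[\xi_k]+\|\gamma_k\|_{L^2(\cN')}
\end{equation}
uniformly in $k$. In case (ii) the right-hand side also bounds $|k|^{\nu+2}|a_k|$. In case (iv), where $\gamma''_k=\Lie_{X_k}\varphi_C$, it also bounds $\|r^i\nabla^i\Lie_{X_k}\epsilon\|_{L^2_\nu}$ for $i\le m+1$, because the dilation only makes $\epsilon$ smaller.

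\emph{Step 3: summation.} Multiply these estimates by $|k|^j$ for $j\leq m$, and sum their squares. The $H^m$ norm of $\gamma$ on $\cN'$ is controlled by interior elliptic estimates. This bounds $\partial_\theta^j\gamma'$ in $L^2_\nu$, where $\gamma'=\sum\gamma_k'$. Elliptic estimates on balls of radius comparable to $r$, applied to $\partial_\theta^j\gamma'$, then bound $\|\gamma'\|_\nu$.

In (iv) the sum $X=\sum X_k$ is locally finite, hence smooth. The forms $\Lie_{X_k}\epsilon$ have distinct frequencies, so their estimates sum in the same way. In (ii) we may drop the cut-offs, since $\|(1-\chi(|k|r))\,d\theta\wedge\tau\|_{L^2_\nu}\lesssim|k|^{\nu+2}$, and similarly for its derivatives along $C$. Finally we take real parts. For other radii, treat finitely many low frequencies by Step 1 alone.
\end{proof}

\section{Construction of the singular \gtwo-spaces}\label{s:singular}

\subsection*{The linear problem}
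Give $M$ the metric of $\varphi_T$. Define $W_\nu(M)$ by using the norm $\|\cdot\|_\nu$ near the circles and the $H^{m+1}$ norm elsewhere. Let $\Pi$ be the $L^2$-orthogonal projection onto the closure of $d\Omega^2_c(M)$. Fix $\mu\in(\frac23,\frac34)$ with $\mu,\mu-3\notin\cD$, and put
\[
\cB=W_\mu\oplus\bigoplus_{i=1}^e\R\,\chi_i\,d\theta\wedge\omega_+ ,
\]
where $\chi_i$ is a cut-off equal to $1$ near the $i$th circle. The isometry $\sigma$ preserves these spaces and commutes with $\Pi$.

\begin{prop}\label{p:global}
The following hold with bounds independent of $T$.
\begin{enumerate}
\item $\Pi$ is bounded on $W_\nu$ for $\nu\in(-\frac52,-2)\setminus\cD$.
\item There is a bounded linear map $P$ from odd $3$-forms in $W_\mu$ to odd $3$-forms in $\cB$ such that $\Pi\xi=P\xi+\Lie_X\varphi_T$, with $X$ a smooth vector field supported near the circles. Moreover $\Pi\xi\in W_{-1}$.
\end{enumerate}
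\end{prop}

\begin{proof}
Let $\xi\in W_\nu$, with $\nu=\mu$ in case (ii). The form $\gamma=\Pi\xi$ solves \eqref{e:lin} on $M$, and $\|\gamma\|_{L^2}\leq\|\xi\|_{L^2}$. Away from the circles the geometry is bounded uniformly in $T$, so elliptic estimates control $\gamma$ in $H^{m+1}$ there.

Near a circle $*=*_C(1+\cA)$, where $\cA=O(r^{5/4})$ is $\theta$-invariant. So $\gamma$ solves \eqref{e:lin} for the cone metric, with $\xi$ replaced by $\xi+\cA(\xi-\gamma)$. Hence, whenever $\gamma\in W_{\nu'}$, we can apply Proposition \ref{p:local} with any admissible weight up to $\min(\nu,\nu'+\frac54)$.

To start, each single component $\gamma_k$ lies in $W_{-3}$ by scaled elliptic estimates. By \ref{p:local}(i) it then satisfies the hypothesis of Lemma \ref{l:energy} on $\Sph^1\times V_+$. Apply that lemma with $w$ a cut-off, multiply by $|k|^j$ and sum. This bounds $\partial_\theta^j\gamma$ in $L^2$ for $j\leq m$, and hence bounds $\gamma$ in $W_{-3}$. Now (i) follows from \ref{p:local}(i).

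In case (ii), \ref{p:local}(ii) gives $\gamma=a(\theta)\,d\theta\wedge\tau+\gamma'$ with $\gamma'\in W_{\nu'}$ for every $\nu'<-\frac74$. The involution $\sigma$ fixes $\theta$. By \eqref{e:parity}, the coefficient of $d\theta\wedge\tau$ in $\sigma^*\gamma$ is therefore $a$ as well. But $\sigma^*\gamma=-\gamma$, so
\[
a=0 .
\]
By \ref{p:local}(iii), $\gamma\in W_{\nu'}$ for every $\nu'<-\frac12$. Since $\mu<-\frac12+\frac54$, we can now apply \ref{p:local}(iv) with weight $\mu$ and $\epsilon=\varphi_T-\varphi_C$. It gives $X$ with $\gamma-\Lie_X\varphi_T$ bounded in $\cB$. Replace $X$ by its average under $\sigma$ and put $P\xi=\gamma-\Lie_X\varphi_T$.
\end{proof}

\subsection*{The nonlinear problem}
The following is a variant of an argument of Joyce \cite[\S10.3]{joyce}. Recall the function $h$ from \eqref{e:hv}.

\begin{lemma}\label{l:joyce}
There is a universal $\varepsilon>0$ with the following property. Let $\varphi$ be a closed \gtwo-structure and $\psi$ a closed $4$-form on a closed manifold, or let $(\varphi,\psi)=(\varphi_T,\psi_T)$ on $M$. Put $\varsigma=\Theta(\varphi)-\psi$. Let $\gamma\in H^5_{\mathrm{loc}}$ be a closed $3$-form with $|\gamma|+|\varsigma|\leq\varepsilon$. Let $\gamma_0=\gamma+\Lie_X\varphi$, where $X$ is smooth and supported away from the support of $\varsigma$; on $M$ assume also that $\gamma_0\in W_{-1}$. If
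\begin{equation}\label{e:joyce}
d*\gamma_0=d\bigl((1+h(\gamma))\varsigma+Q_\varphi(\gamma)\bigr),
\end{equation}
then $\varphi+\gamma$ is smooth and torsion-free.
\end{lemma}

\begin{proof}
With $d\gamma=0$, equation \eqref{e:joyce} is an overdetermined elliptic system for $\gamma\in C^{1,1/2}$, so $\gamma$ is smooth. Let $h=h(\gamma_0)$ and $v=v(\gamma_0)$. The form $D\Theta_\varphi(\Lie_X\varphi)=\Lie_X\Theta(\varphi)$ is closed, and $h=h(\gamma)$ on the support of $\varsigma$. So by \eqref{e:joyce} and \eqref{e:hv},
\[
d\Theta(\varphi+\gamma)=d\bigl(*\gamma_0+D\Theta_\varphi(\gamma_0)-h\varsigma\bigr)=dh\wedge\psi+dv\wedge\varphi .
\]
For any closed \gtwo-structure, $d\Theta$ has no component of type $7$. Applying this to $\varphi+\gamma$ gives
\[
|dh\wedge\Theta(\varphi)+\pi_7(dv)\wedge\varphi|\lesssim\varepsilon(|dh|+|dv|).
\]
The square of the left-hand side is $3|dh|^2+4|\pi_7dv|^2$ plus a constant multiple of $*(dh\wedge dv\wedge\Theta(\varphi))$. By Stokes' theorem
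\[
\int dh\wedge dv\wedge\psi=0,\qquad\int dv\wedge dv\wedge\varphi=0 ;
\]
on $M$ there are no boundary terms because $\gamma_0/r$ and $\nabla\gamma_0$ lie in $L^2$. The second identity says that $\|dv\|^2=3\|\pi_7dv\|^2$. Therefore $\|dh\|^2+\|dv\|^2\lesssim\varepsilon(\|dh\|^2+\|dv\|^2)$, and so $dh=0$ and $dv=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Write $Q=Q_{\varphi_T}$. Near a circle,
\[
\Theta(\varphi_T+c\,d\theta\wedge\omega_+)=\tfrac12\omega_+^2-(1+c)\,d\theta\wedge\Imag\Omega_+
\]
is affine in $c$, so $Q(c\,d\theta\wedge\omega_+)=0$. Hence $Q$ maps a small ball in $\cB$ into $W_\mu$, and
\[
\|Q(\gamma_1)-Q(\gamma_2)\|_\mu\lesssim(\|\gamma_1\|_\cB+\|\gamma_2\|_\cB)\|\gamma_1-\gamma_2\|_\cB
\]
uniformly in $T$. If $\gamma$ is odd then $h(\gamma)$ and $Q(\gamma)$ are invariant. By Proposition \ref{p:global}(ii), for large $T$ the map
\[
\gamma\mapsto P*\bigl((1+h(\gamma))\varsigma_T+Q(\gamma)\bigr)
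\]
is a contraction on a ball of radius $O(e^{-cT})$ in the odd part of $\cB$. Its fixed point $\gamma$ is closed and satisfies \eqref{e:joyce}. So $\bphi=\varphi_T+\gamma$ is torsion-free and odd. Near the $i$th circle it differs from $L_i\,d\theta\wedge\omega_C+\Real\Omega_C$ by an element of $W_\mu$, where $L_i=1+O(e^{-cT})$. This also identifies the completion.

As $M$ is simply connected, the holonomy is \gtwo{} unless there is a nonzero parallel $1$-form \cite{bryant}. Such a form would be the differential of a bounded harmonic function, which is constant by the next lemma.
\end{proof}

\begin{lemma}\label{l:liouville}
A harmonic function or $1$-form $v$ on $(M,\bphi)$ with $|v|\lesssim r^{-3}$ is parallel.
\end{lemma}

\begin{proof}
Let $f=(1+|v|^2)^{1/2}$. Since the metric is Ricci-flat, Bochner's formula gives $-d^*df\geq f^{-3}|\nabla v|^2$. Integrate against a cut-off that rises from $0$ to $1$ on $\rho\leq r\leq2\rho$. After two integrations by parts the left-hand side is $O(\rho^{-3}\rho^{-2}\rho^6)$, which tends to $0$.
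\end{proof}

\section{Construction of the transitions}\label{s:trans}

Put $\delta=\frac35$, so that $\frac12<\delta<\mu$. Near the $i$th circle we now use the coordinate $x=L_i\theta$ and write $\varphi_C=dx\wedge\omega_C+\Real\Omega_C$. After a dilation, Proposition \ref{p:local} applies to this structure too. We label the rulings so that $Z_Y$ is the small resolution with $a>0$. We treat both cases together, with $p=3$ in case (F) and $p=2$ in case (Y).

\subsection*{Infinitesimal desingularisations}

\begin{prop}\label{p:alpha}
Assume \textup{(F)} or \textup{(Y)}, and let $T$ be large. There is a closed $3$-form $\alpha$ on $M$ such that $\alpha^*=D\Theta_{\bphi}(\alpha)$ is closed and $\alpha=\lambda+O(r^{\delta-p})$ near each circle, where
\begin{itemize}
\item in case \textup{(F)}, $\lambda=b_i\,\eta\wedge\tau$ and $\alpha$ is odd;
\item in case \textup{(Y)}, $\lambda=a_i(x)\,dx\wedge\tau$, and $a_i\in H^m$ is everywhere positive.
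\end{itemize}
\end{prop}

\begin{proof}
It is enough to make $\alpha$ closed and coclosed. Indeed $\pi_1\alpha$ and $\pi_7\alpha$ are then harmonic, hence parallel by Lemma \ref{l:liouville}, and so $\alpha^*$ is closed. Write the Hodge star of $\bphi$ as $\bar*=*(1+B)$, where $*$ is that of $\varphi_T$. Multiplication by $B$ has norm $O(e^{-cT})$ on each $W_\nu$.

\emph{Case} (F). By the Gysin sequence of $\bigcup\Gamma_i\subset Z_Y$, there is a closed $3$-form $\alpha^0$ on $Z_Y\setminus\bigcup\Gamma_i$ equal to $b_i\,\eta\wedge\tau$ near the $i$th node. Since $H^3(S_+)=0$ we may take it to vanish near $S_+$, and so regard it as a form on $M$. The form $*_C(\eta\wedge\tau)=\pm dx\wedge d\log r\wedge\tau$ is exact. Cutting off its primitive, we can write $\bar*\alpha^0$ as an exact form plus $*\xi$, with $\xi\in W_{\mu-3}$. By Proposition \ref{p:global}(i) and a Neumann series, the equation $\gamma=-\Pi(\xi+B\gamma)$ has a solution in $W_{\mu-3}$. Then $\Pi(\xi+\gamma+B\gamma)=0$, so $\alpha^0+\gamma$ is closed and $\bphi$-coclosed. By \eqref{e:parity}, its odd part $\alpha$ has the same leading terms.

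\emph{Case} (Y). Represent $\kappa$ on $V_+$ by a closed form that equals $c_i\tau$ near the $i$th node, where $c_i>0$, and equals a fixed form $\kappa_S$ from $S_+$ on the cylindrical end. Under \eqref{e:glue}, $d\theta\wedge\kappa_S$ becomes $d\vartheta\wedge\kappa_S$. This extends to a closed form on $V_-$ because $[\kappa_S]\perp N_-$. We get a closed form $\alpha^0$ on $M$ extending $d\theta\wedge\kappa$.

Fix $\nu\notin\cD$ slightly below $-2$, with $\nu+\mu>\delta-2$. Then $\|\alpha^0\|_\nu\lesssim T^{1/2}$. Put $\alpha^1=(1-\Pi)\alpha^0$, and solve $\alpha=\alpha^1-\Pi B\alpha$ in $W_\nu$. Then $\Pi(1+B)\alpha=0$, so $\alpha$ is closed and $\bphi$-coclosed. Near a circle $\bar*=*_C(1+\cA)$ with $\cA$ bounded in $W_\mu$. Proposition \ref{p:local}(ii), applied with $\xi=-\cA\alpha$, gives
\begin{equation}\label{e:alpha}
\alpha=a(\theta)\,d\theta\wedge\tau+O(T^{1/2}r^{\delta-2}),\qquad\|a\|_{H^m}\lesssim T^{1/2}.
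\end{equation}
The forms $\alpha$ and $\alpha^0$ have the same periods. Integrating over $\Sph^1\times\Sph^2$ and letting $r\to0$ shows that the mean of $a$ is $c_i$.

It remains to show that $a$ is nearly constant. Extend $t$ smoothly over $V_+$, with $t=0$ near the nodes. On the region $t\leq T-1$ of $\Sph^1\times V_+$, the form $\alpha^1$ is closed and coclosed for the product metric. Apply Lemma \ref{l:energy} with $\xi=0$ and $w=e^{-\varepsilon t}$, cut off on $T-2\leq t\leq T-1$, for a small fixed $\varepsilon<c$. It shows that the part of $\alpha^1$ of nonzero frequency has $L^2$ norm $O(T^{1/2}e^{-\varepsilon T})$ near the circles. The same is then true of $\alpha$, because $B$ is small. Restricting \eqref{e:alpha} to $\rho\leq r\leq2\rho$ gives
\[
\rho\,\|a-c_i\|_{L^2}\lesssim T^{1/2}(e^{-\varepsilon T}+\rho^{1+\delta}).
\]
With $\rho=e^{-\varepsilon T/2}$ we see that $\|a-c_i\|_{L^2}$ is exponentially small. Interpolating with the $H^m$ bound, $a\to c_i$ uniformly as $T\to\infty$. So $a_i=a/L_i$ is positive for large $T$.
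\end{proof}

From now on $T$ is fixed. Near a circle define the closed $4$-form
\[
\lambda^*=b_i\,dx\wedge\tfrac{dr}r\wedge\tau\quad\text{in case (F)},\qquad
\lambda^*=d\bigl(a_i(x)\,u\,\eta\wedge\tau\bigr)\quad\text{in case (Y)}.
\]
In case (F) it equals $D\Theta_{\varphi_C}(\lambda)$, by \eqref{e:smooth}. In case (Y) it differs from $D\Theta_{\varphi_C}(\lambda)=a_i\,\omega_C\wedge\tau$ by $O(r^{-1})$. So $\alpha^*=\lambda^*+O(r^{\delta-p})$.

\begin{lemma}\label{l:prim}
Near each circle we can write
\[
\bphi=\varphi_C+d\beta_0,\quad\Theta(\bphi)=\Theta(\varphi_C)+d\beta_0^*,\quad
\alpha=\lambda+d\beta_1,\quad\alpha^*=\lambda^*+d\beta_1^*,
\]
with $\beta_0,\beta_0^*=O(r^{1+\delta})$ and $\beta_1,\beta_1^*=O(r^{1+\delta-p})$.
\end{lemma}

\begin{proof}
A closed $q$-form on $\cN_1$ that is $O(r^\nu)$, with $\nu+q>1$, has a primitive $O(r^{\nu+1})$ given by integrating radially from $r=0$. This covers every case except $\alpha-\lambda$ in case (F).

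In that case the restriction of $\alpha-\lambda$ to each slice $\{x\}\times C$ still has a radial primitive $\beta=O(r^{\delta-2})$. Then $\alpha-\lambda-d\beta=dx\wedge\varrho_x$, where $\varrho_x=O(r^{\delta-3})$ is a closed $2$-form on the slice. Let $\Sph^2_r$ be a fixed generator of $H_2(\Sigma)$, dilated to radius $r$. Since $\int_{\Sph^2_r}\partial_x\beta=O(r^\delta)$, the period of $\varrho_x$ equals $\lim_{r\to0}\int_{\Sph^2_r}\partial_x\ip\alpha$. The same holds with $\Sph^2_r$ replaced by $\sigma(\Sph^2_r)$, which is homologous to it by \eqref{e:parity}. As $\alpha$ is odd, the period vanishes. So $\varrho_x$ has a primitive on the link $r=1$, given by Hodge theory. Integrating radially from $r=1$ extends this to a primitive that is $O(r^{\delta-2})$.
\end{proof}

\subsection*{The approximate solutions}
For small $s>0$, define closed forms on the product of the $i$th circle with a smoothing or a small resolution of $C$ by
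\begin{align*}
\text{(F)}\qquad&\varphi^s=dx\wedge\omega^{s^3b_i}+\Real\Omega^{s^3b_i},&&\psi^s=\Theta(\varphi^s);\\
\text{(Y)}\qquad&\varphi^s=dx\wedge\omega_{s^2a_i(x)}+\Real\Omega_C,&&\psi^s=d\Upsilon_{s^2a_i(x)}-dx\wedge\Imag\Omega_C .
\end{align*}
In case (Y) we have $\psi^s-\Theta(\varphi^s)=dx\wedge\partial_x\Upsilon_{s^2a_i(x)}$. Fix a large $R$. We write $r\leq Rs$ for the compact core of the model, and extend $r$ over it as a function of size $O(s)$. For $r\geq Rs$,
\[
\varphi^s=\varphi_C+s^p\lambda+d\varrho,\qquad\psi^s=\Theta(\varphi_C)+s^p\lambda^*+d\varrho^*,\qquad\varrho,\varrho^*=O(s^4r^{-3}).
\]
In case (Y) the primitives are the remainders in \eqref{e:res}, the first one wedged with $-dx$. In case (F) they come from integrating the remainders in \eqref{e:smooth} radially from infinity. Expanding $\Theta(\varphi^s)$ gives
\begin{equation}\label{e:model}
d\varrho^*=D\Theta_{\varphi_C}(d\varrho)+Q_{\varphi_C}(s^p\lambda+d\varrho)+O(s^4r^{-3}).
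\end{equation}
The last term is zero in case (F) and equals $dx\wedge\partial_x\varrho^*$ in case (Y).

Let $\zeta$ be a function of $r/s$ that vanishes for $r\leq Rs$ and equals $1$ for $r\geq2Rs$. Let $\chi$ be a fixed cut-off supported in the charts and equal to $1$ for $r\leq r_0$. Define a closed $3$-form on $M_F$ or $M_Y$ by
\[
\varphi_s=\begin{cases}\varphi^s+d\bigl(\zeta(\beta_0+s^p\beta_1)\bigr)&\text{where }r\leq r_0,\\
\bphi+s^p\alpha+d(\chi\varrho)&\text{outside }r<2Rs.\end{cases}
\]
The two expressions agree on the overlap. Define a closed $4$-form $\psi_s$ in the same way from $\psi^s$, $\Theta(\bphi)$ and the starred forms. For small $s$ the form $\varphi_s$ is a \gtwo-structure.

\begin{lemma}\label{l:error}
The error $\varsigma_s=\Theta(\varphi_s)-\psi_s$ satisfies $|\nabla^j\varsigma_s|\lesssim s^4(r+s)^{\delta-4-j}$ for $j\leq8$. Here $r$ is taken to be constant away from the charts.
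\end{lemma}

\begin{proof}
For $r\leq2Rs$, the terms containing $\zeta$ are $O(s^\delta)$ and $\psi^s-\Theta(\varphi^s)=O(s)$. Elsewhere the terms linear in $\alpha$ cancel, and
\[
\varsigma_s=D\Theta_{\bphi}(d(\chi\varrho))+Q_{\bphi}(s^p\alpha+d(\chi\varrho))-d(\chi\varrho^*).
\]
For $r\geq r_0$ this is $O(s^4)$. For $2Rs\leq r\leq r_0$ put $\gamma=s^p\lambda+d\varrho$. By \eqref{e:model},
\[
\varsigma_s=(D\Theta_{\bphi}-D\Theta_{\varphi_C})(d\varrho)+Q_{\bphi}(\gamma+s^pd\beta_1)-Q_{\varphi_C}(\gamma)+O(s^4r^{-3}).
\]
Now use $\bphi-\varphi_C=O(r^\delta)$, $d\varrho=O(s^4r^{-4})$, $\gamma=O(s^2r^{-2})$ and $s^pd\beta_1=O(s^2r^{\delta-2})$.
\end{proof}

So far we have only shown that $\varphi_s$ and $\psi_s$ have finitely many derivatives. We make them smooth by applying a heat operator for a very short time, depending smoothly on $s$. This keeps them closed, and changes neither their cohomology classes nor the estimates above.

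\subsection*{The torsion-free structures}

\begin{proof}[Proof of Theorem \ref{t:main}(ii) and (iii)]
Rescale lengths by $s^{-1}$, and $q$-forms by $s^{-q}$. Near the cores the rescaled structures approach products of $\R$ with a compact family of smooth asymptotically conical models. Thus the rescaled manifolds have injectivity radius bounded below and $C^8$-bounded geometry, uniformly in $s$. Consequently $H^5$ is an algebra that embeds in $C^1$, with uniform constants. The projection $\Pi$ onto exact $3$-forms has norm $1$ on $L^2$, so it is uniformly bounded on $H^5$ by local elliptic estimates. By Lemma \ref{l:error}, in the rescaled metric
\[
\|\varsigma_s\|_{H^5}^2\lesssim s^{-7}\int_0^1s^8(r+s)^{2\delta-8}(r+s)^5\,dr\lesssim s^{2\delta-1}=s^{1/5}.
\]
This is where $\delta>\frac12$ is needed. For small $s$, the map $\gamma\mapsto\Pi*((1+h(\gamma))\varsigma_s+Q_{\varphi_s}(\gamma))$ is therefore a contraction on a ball of radius $O(s^{1/10})$ in $H^5$. By Lemma \ref{l:joyce} its fixed point gives a torsion-free \gtwo-structure. Scaling back, we obtain $\tilde\varphi_s$ cohomologous to $\varphi_s$, with
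\begin{equation}\label{e:close}
\|\tilde\varphi_s-\varphi_s\|_{C^0}\lesssim s^{1/10}.
\end{equation}
It depends smoothly on $s$, by the implicit function theorem and elliptic regularity. Its holonomy is \gtwo{} because the manifold is closed and simply connected \cite[\S10.2]{joyce}.

By \eqref{e:close}, $\tilde\varphi_s-\bphi\to0$ uniformly outside the tubes $r\leq s^{1/2}$. On each tube, and on the corresponding tube in $\bar M$, the projection to the circle is $(1+o(1))$-Lipschitz. Its fibres have diameter $O(s^{1/2})$, and $|\partial_x|=1+o(1)$. This gives Gromov--Hausdorff convergence to $\bar M$.

Finally, identify the manifolds for nearby values of $s$ by dilations on the cores, cut off on $Rs\leq r\leq2Rs$. The explicit formula for $\varphi_s$ then gives $|s\,\partial_s\varphi_s|\lesssim s^2(r+s)^{-2}$. So the class $\partial_s[\tilde\varphi_s]$ has a representative with $L^2$ norm $O(s)$. The speed of the path in the moduli space is the $L^2$ norm of the harmonic representative, which is no larger. Hence the length is finite.
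\end{proof}

\section{Examples: \gtwo-transitions}\label{s:examples}

For a building block let $K$ be the kernel of $H^2(V)\to H^2(S)$. If $N_+\perp N_-$, then by \cite[\S4]{chnp} the twisted connected sum of two smooth blocks has
\begin{equation}\label{e:betti}
b^2=\rk K_++\rk K_-,\qquad b^3=23+b^3(Z_+)+b^3(Z_-)+b^2 .
\end{equation}

\subsection*{The K3 surface and the second block}
Let $S\subset\PP^3$ be the quartic $G=0$, where
\[
G=5\sum x_j^4-2\Bigl(\sum x_j^2\Bigr)^2 .
\]
At a singular point with $n$ nonzero coordinates, each of these would satisfy $5x_j^2=2\sum x_i^2$, which forces $2n=5$. So $S$ is smooth. Let $A$ be the hyperplane class and $\sigma$ complex conjugation. Choose a hyper-K\"ahler structure with $[\omega^I]=A$ and $\sigma^*\omega^J=\omega^J$. Let $S_-=(S,J)$, with the rotated hyper-K\"ahler structure, and let $\hkr$ be the identity. Then $\sigma$ is a holomorphic non-symplectic involution of $S_-$.

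The quadratic form $q(y)=5\sum y_j^2-2(\sum y_j)^2$ has signature $(3,1)$, and $y_j=x_j^2$ maps $S$ to the quadric $q=0$. Its rulings pull back to classes $D$ and $D'$ with $D^2=0$, $A\cdot D=4$, $D+D'=2A$ and $\sigma^*D=-D'$. So $\kappa=D-A$ satisfies
\begin{equation}\label{e:kappa}
\sigma^*\kappa=\kappa,\qquad\kappa^2=-4,\qquad\kappa\cdot[\omega^J]=0 .
\end{equation}

\begin{lemma}\label{l:k3}
The quotient $S_-/\sigma$ is $\PP^1\times\PP^1$, the branch curve is smooth of bidegree $(4,4)$, and $[\omega^J]$ is a multiple of the pull-back of $\oo(1,1)$.
\end{lemma}

\begin{proof}
In the simplex $y_j\geq0$, $\sum y_j=1$, the equation $q=0$ reads $\sum y_j^2=\frac25$. Since $\frac13<\frac25<\frac12$, this sphere crosses every face and misses every edge. Its part inside the simplex is a sphere with four holes. The real locus $S(\R)$ is made of eight copies of this surface, glued along their boundaries by the coordinate reflections. So the fixed curve of $\sigma$ is connected, with Euler characteristic $-16$ and genus $9$. By Nikulin's classification \cite[\S3.10]{nikulin}, the invariant lattice $H^+\subset H^2(S;\Z)$ then has rank $2$ and discriminant of absolute value $4$.

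The quotient is a smooth surface with $b^1=0$ and $b^2=2$, and $|{-2K}|$ contains the irreducible branch curve. It is therefore a Hirzebruch surface $\mathbb F_n$ with $n\leq2$. Comparing discriminants, $H^+$ is the pull-back of $H^2(\mathbb F_n;\Z)$. For $n=1$ its quadratic form would be $2(k^2-l^2)$, which does not represent $\kappa^2=-4$. So the form is $4kl$, and $\pm\kappa$ are its only vectors of square $-4$. For $n=2$ the negative section would pull back to an effective divisor of class $\pm\kappa$. This contradicts \eqref{e:kappa}, since $\omega^J$ is K\"ahler. Hence $n=0$ and $\kappa$ is the difference of the two rulings. The last claim now follows from \eqref{e:kappa}.
\end{proof}

Embed $\PP^1\times\PP^1$ as a hyperplane section of a smooth quadric in $\PP^4$. By Bertini's theorem the branch curve extends to a smooth quartic section of this quadric. The double cover branched there is a Fano $3$-fold of Picard rank $1$, in the deformation family of the quartics, and $S_-$ is an anticanonical divisor in it. Let $Z_-$ be its blow-up along the base curve of a general pencil of hyperplane sections containing $S_-$. This is a building block with $K_-=0$ and $b^3(Z_-)=66$ \cite[\S\S3, 7]{chnp}. The covering involution $\sigma_-$ preserves every fibre. By Lemma \ref{l:k3}, $N_-\otimes\R$ is spanned by $[\omega^J]$, which is the restriction of a K\"ahler class.

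Thus $Z_-$ has an equivariant matching with \emph{any} nodal block with a Lorentzian real structure that restricts to $(S,A,\sigma)$. Moreover $N_-$ is orthogonal to every divisor class on $S$.

\subsection*{No 1: from a Fano to a semi-Fano $3$-fold}
Let $X\subset\PP^4$ be the quartic \eqref{e:quartic}, that is, $q(y)=0$ with $y_j=x_j^2-x_0^2$. Its hyperplane section $x_0=0$ is $S$, so its singular points have $x_0\neq0$. At such a point the $x_0$-derivative gives $\sum y_j=0$, and the other derivatives then give $x_jy_j=0$. Each $y_j$ is therefore $0$ or $-x_0^2$, so they all vanish. The singular points are thus the $16$ real points $(1:\pm1:\pm1:\pm1:\pm1)$. The $y_j$ are real local coordinates there, so these points are nodes of signature $(3,1)$.

Choose a general real linear form $l$, and let $Z_+\subset X\times\PP^1$ be the graph of $f_+=l/x_0$, polarised by $\oo(1,1)$. The family $q(y)=\epsilon x_0^4$ shows that $Z_+$ is a nodal block. Complex conjugation is a Lorentzian real structure. The smoothing $Z_F$ is the block of a smooth quartic $F$, so it has $K=0$ and $b^3=66$.

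Over $\C$ we can write the equation of $X$ as $q_1q_2=q_3q_4$, with quadrics $q_j$. The graph $Y$ of $q_1/q_3$ is a projective small resolution. Its fibre class restricts to $D$ on $S$, for a suitable labelling, and has degree $1$ on each $\Gamma_i$. Quartics of this form with exactly $16$ nodes make up a connected family. So $Y$ is deformation equivalent to the semi-Fano $3$-fold of \cite[\S7]{chnp} obtained from a quartic containing an intersection of two quadrics. In particular $Y$ has Picard rank $2$, and its block $Z_Y$ has $K=0$ and $b^3=36$.

The $16$ curves $\Gamma_i$ have the same intersection numbers with every class in $H^2(Z_Y;\R)$. They are therefore homologous, and (F) holds with $b_i=(-1)^i$. Condition (Y) holds with $\kappa=D-A$. Theorem \ref{t:main} and \eqref{e:betti} now give the result announced in the Introduction.

\begin{theorem}
There is a compact space $\bar M$ with holonomy \gtwo{} and conifold singularities along $16$ circles that is the limit, at finite distance, of holonomy \gtwo{} metrics on each of two simply connected closed $7$-manifolds $M_F$ and $M_Y$. Their Betti numbers $(b^2,b^3)$ are $(0,155)$ and $(0,125)$.
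\end{theorem}

\subsection*{No 2: a transition that changes $b^2$}
The real line $x_1=x_2$, $x_3=x_4$ meets $S$ in four distinct real points. Take two pairs of real planes that intersect in four general lines close to this one, and perturb them. We get real quadrics $q_1,q_2$ such that $q_1=q_2=G=0$ consists of $16$ distinct real points, while the quadric $q_1+iq_2=0$ and its intersection with $S$ are smooth.

Let $Z_+\subset\PP^3\times\PP^1$ be the graph of $f_+=(q_1^2+q_2^2)/G$. Its singular points are $16$ nodes $q_1^2+q_2^2=f_+G$, all real of signature $(3,1)$. Deforming $q_1^2+q_2^2$ to a general quartic smooths $Z_+$ to the block $Z_F$ of $\PP^3$, which has $K=0$ and $b^3=66$. A small resolution $Z_Y$ is obtained from $\PP^3$ by blowing up in turn the two conjugate base curves, each of genus $9$. It has $\rk K=1$ and $b^3=36$.

The space $H^2(Z_Y;\R)$ is spanned by the hyperplane class and the two components of $f_+^{-1}(0)$. These have degrees $0$, $1$ and $-1$ on every $\Gamma_i$. So (F) holds as before, and (Y) holds with $\kappa$ the class of one component. We obtain a transition from $(b^2,b^3)=(0,155)$ to $(1,126)$.

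In this example $\kappa|_S=0$, so (Y) places no restriction on $N_-$. We may therefore replace $S$ by any smooth real quartic that meets a real line in four distinct real points, and take for $Z_-$ the Kovalev--Lee block \cite{kl} of the non-symplectic involution $\sigma$ of $(S,J)$. Each such choice gives a transition that raises $b^2$ by $1$ and lowers $b^3$ by $29$.

\section{Review and Outlook}\label{s:close}

Theorem \ref{t:main} reduces the construction of a metric \gtwo{} conifold transition to real algebraic geometry: one needs a nodal block with a Lorentzian real structure, an equivariant matching, and the homological conditions (F) and (Y). We have not shown that every pair of related manifolds in \cite[\S8]{chnp} can be treated in this way. It would be interesting to know how much of the geography of twisted connected sums is connected by these transitions.

Without the involution there is no reason for the function $a(\theta)$ of Proposition \ref{p:local} to vanish. Where it changes sign one expects isolated conical singularities, in line with the conjecture of Donaldson and Witten recorded in \cite{chen}. The spaces $\bar M$ are exact solutions about which that question can be posed as a perturbation problem.

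Finally, the metrics on $M_Y$ contain shrinking copies of $\Sph^1\times\Sph^2$ that are almost calibrated. We expect them to be close to rigid associative submanifolds like those of \cite[\S5]{chnp}, but we have not proved this.

\end{document}
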